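\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ps}{\mathrm{ps}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\aut}{\mathrm{aut}}
\newcommand{\rbar}{\bar r}
\newcommand{\rhobar}{\bar\rho}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}

\title{The trianguline variety and residually reducible eigenvarieties}
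\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Breuil, Hellmann and Schraen proved that the patched eigenvariety of a definite unitary group is a union of irreducible components of a trianguline variety, and deduced that the eigenvariety is cut out by local conditions. They assume that the residual representation is irreducible over $F(\zeta_p)$. We prove the second statement, and a local form of the first, for an arbitrary residual representation, at the points satisfying a big image condition in characteristic zero. Under the usual hypotheses every point satisfies this condition. In general every point with Zariski dense image does, unless the residual semisimplification is a twist of a sum of powers of the cyclotomic character. We also obtain an automorphy lifting theorem for residually reducible crystalline representations which need not be ordinary.
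\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\geq2$ and let $p$ be a prime not dividing $2n$. We extend the modular interpretation of the trianguline variety given in \cite{BHS} to residual representations which are reducible or have small image.

Let $F$ be a CM field with $\zeta_p\notin F$, unramified at all finite places over its maximal totally real subfield $F^+$. Let $G$ be a unitary group in $n$ variables attached to $F/F^+$, compact at infinity and quasi-split at all finite places. Let $S$ be a finite set of places of $F^+$ split in $F$, containing those above $p$, and choose $\tilde v|v$ for $v\in S$. Let $U^p=\prod U_v$ be a tame level, hyperspecial outside $S$, with $U_v$ torsion-free for some $v\in S$.

We use the group $\cG_n=(\GL_n\times\GL_1)\rtimes\{1,\jmath\}$ of \cite[\S2.1]{CHT}. Fix a continuous homomorphism
\[\rbar:G_{F^+,S}\longrightarrow\cG_n(k)\]
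over a finite field of characteristic $p$, with $\rbar^{-1}(\cG_n^0)=G_{F,S}$ and multiplier $\varepsilon^{1-n}\delta_{F/F^+}^n$. \emph{We assume nothing about its image.} All lifts $r$ of $\rbar$ have this multiplier, and we write $\rhobar$, $\rho$ for the underlying $n$-dimensional representations of $G_F$.

Let $\cE$ be the part of the eigenvariety of tame level $U^p$ with residual representation $\rhobar^{\rm ss}$. Its points are pairs $(\rho,\delta)$, where $\delta$ is a character of the diagonal torus $T_p$ of $G(F^+\otimes\Q_p)$. On the local side we have, in the notation of \cite{BHS},
\[X^\loc=\iota\Big(\prod_{v|p}X^\square_{\rm tri}(\rhobar_{\tilde v})\Big)\times\fX^\square_{\rhobar^p}.\]
Here $X_{\rm tri}^\square$ is the trianguline variety, $\iota$ is a normalizing twist, and $\fX^\square_{\rhobar^p}$ is the reduced space of lifts at the places of $S$ not above $p$.

Suppose that $p>2n+1$ and that $\rhobar|_{G_{F(\zeta_p)}}$ is absolutely irreducible. The main theorem of \cite{BHS} (Thm.~3.20) says that the patched eigenvariety is a union of irreducible components of $X^\loc\times\U^g$, where $\U$ is the open unit disc. It follows (Thm.~4.2) that $\cE$ is the inverse image of a union of irreducible components of $X^\loc$. We replace the residual hypothesis by a condition in characteristic zero. For $h\in\GL_n(\bar\Z_p)$ and $\alpha\in\bar k$, let $e_\alpha(h)$ be the spectral projector of $h$ for the eigenvalues which reduce to $\alpha$.

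\begin{defi}
A lift $r$ of $\rbar$ is \emph{large} if the matrices $e_\alpha(\rho(\gamma))$, for $\gamma\in G_{F(\zeta_{p^\infty})}$ and $\alpha\in\bar k$, span $M_n(\bar\Q_p)$.
\end{defi}

Under the hypotheses of \cite{BHS} every lift is large. If we only assume that $\rhobar^{\rm ss}|_{G_{F(\zeta_p)}}$ is \emph{not scalar}, then every lift whose image has Zariski closure containing $\mathrm{SL}_n$ is large (Lemma \ref{examples}). The constituents of $\rhobar$ may have arbitrary multiplicities. Our main result is the following.

\begin{theo}\label{main}
There is a union $X^\aut$ of irreducible components of $X^\loc$ such that, for every large lift $r$ of $\rbar$ and every continuous character $\delta$ of $T_p$,
\[(\rho,\delta)\in\cE\quad\Longleftrightarrow\quad\big((\rho|_{G_{F_{\tilde v}}})_{v\in S},\delta\big)\in X^\aut.\]
\end{theo}

Along the way we attach a framed patched eigenvariety $X_Q^\square$ to each Taylor--Wiles system $Q$, and prove the following (Theorem \ref{components}).

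\begin{theo}\label{patched}
Let $x$ be a point of $\cE$ given by a large lift of $\rbar$. For a suitable $Q$, the completion of $X_Q^\square$ at $x$ is a union of irreducible components of the completion of $X^\loc\times\U^g$ at the image of $x$.
\end{theo}

The same proof gives an automorphy lifting theorem.

\begin{theo}\label{lifting}
Let $r_0,r_1$ be large lifts of $\rbar$, crystalline above $p$ with the same regular Hodge--Tate weights. Suppose that for each $v\in S$ their restrictions to $G_{F_{\tilde v}}$ lie on a common geometric irreducible component of the space of lifts (crystalline of these weights if $v|p$). If $\rho_0$ is automorphic, then so is $\rho_1$.
\end{theo}

The results of \cite{BHS} were extended to odd $p$ and adequate residual image in \cite{BHS2}. For reducible $\rhobar$, automorphy lifting theorems are due to Skinner--Wiles \cite{SW} and Pan \cite{Pa} when $n=2$. For general $n$, Thorne \cite{Th2} and Allen--Newton--Thorne \cite{ANT} treat ordinary representations with a Steinberg place and multiplicity-free reduction. Newton and Thorne \cite{NT2} patch near a classical point without residual hypotheses. Theorem \ref{patched} is a finite slope version of their idea, using the parahoric levels of \cite{Th1}.

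The main difficulty is to pass from Theorem \ref{patched} to Theorem \ref{main}. When $\rhobar$ is reducible, the patched deformation ring need not be a power series ring over the local one, so two lifts over the same local component have no visible reason to lie on the same patched component. We show that they do after a solvable base change (Theorem \ref{interpolation}). As in \cite{SW}, we go through an irreducible representation in characteristic $p$. Here we manufacture it by adjoining two generic matrices to the image of Galois. Base change realizes this enlarged representation to any finite order, and a Hensel lemma corrects the error using ramification at Taylor--Wiles primes. These two steps are modelled on the Scholz--Reichardt--Shafarevich method \cite[\S9.6]{NSW} and on the approximation arguments of \cite{El} and \cite{FKP}.

Ideally, largeness would be replaced by irreducibility of $\rho|_{G_{F(\zeta_{p^\infty})}}$. We do not prove this. In particular, if $\rhobar^{\rm ss}$ is a twist of a sum of powers of the cyclotomic character, no lift is large and our theorems say nothing. We work with reduced spaces throughout, and we do not determine which components belong to $X^\aut$.

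Section \ref{sec2} is Galois-theoretic and ends with the interpolation theorem. Section \ref{sec3} constructs $X_Q^\square$ and proves Theorem \ref{patched}. Theorems \ref{main} and \ref{lifting} are proved in Section \ref{sec4}. The appendix contains two independent results used in Section \ref{sec2}.

\emph{Notation.} The coefficient field $L/\Q_p$ has ring of integers $\cO$, uniformizer $\varpi$ and residue field $k$. It is enlarged when necessary; in particular $k$ contains the eigenvalues of all $\rhobar(\gamma)$. We write $\mathcal C$ for the category of complete noetherian local $\cO$-algebras with residue field $k$. For $B\in\mathcal C$ and $h\in\GL_n(B)$, Hensel's lemma defines $e_\alpha(h)\in B[h]$. We put $d=[F^+:\Q]$. The spaces of characters of $T_p$ and of its maximal compact subgroup are $\widehat T$ and $\mathcal W$, so $\dim\mathcal W=nd$. We write $\ad$ for $M_n$ with its action of $\cG_n$, $N^\vee$ for the Pontryagin dual and $\ell$ for length. Irreducible means absolutely irreducible. Other normalizations are those of \cite{BHS}.

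\section{Deformation spaces}\label{sec2}

\subsection{Lifts and determinants}\label{lifts}

Let $F_1$ be the extension of $F(\zeta_p)$ cut out by $\rbar$. For a finite set $S'\supset S$, let $\Gamma_{S'}$ be the Galois group over $F^+$ of the maximal pro-$p$ extension of $F_1$ unramified outside $S'$. Put $\Gamma=\Gamma_S$. Both $\varepsilon$ and the lifts of $\rbar$ factor through $\Gamma$. For $v\in S$ we fix a decomposition group $G_v\to\Gamma$ at $\tilde v$.

A \emph{group over $\Gamma$} is a topologically finitely generated profinite group $\Lambda$ with a continuous surjection onto $\Gamma$. We write $\Lambda^0$ and $\Lambda^1$ for its subgroups fixing $F$ and $F(\zeta_{p^\infty})$. Lifts of $\rbar$ to $\Lambda$, and their largeness, are defined as for $\Gamma$.

A \emph{framed lift} over $B\in\mathcal C$ is a lift $r$ together with matrices $g_v\in1+M_n(\fm_B)$ for $v\in S$. Its \emph{local components} are the $g_v^{-1}\rho|_{G_v}g_v$. Framed lifts to $\Gamma$ are represented by a ring $R^\square$, which is an algebra over the completed tensor product $R^\loc$ of the local lifting rings. Let $R^\ps$ be the universal ring for continuous determinants $D$ of $\Gamma^0$ which lift that of $\rhobar$ and satisfy $D^c=D^\vee\otimes\varepsilon^{1-n}$. It is noetherian \cite[Prop.~3.7]{Ch}. The corresponding rigid spaces are $\fX^\square$, $\fX^\loc$ and $\fX^\ps$. We use two standard facts.

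(a) Over the irreducible locus of $\fX^\ps$, the universal determinant comes from a representation in an Azumaya algebra \cite[Thm.~2.22, \S4.2]{Ch}. Over this locus $\fX^\square\to\fX^\ps$ is smooth of relative dimension $n^2(1+|S|)$, because the $\cG_n$-valued deformations with a given determinant form one free orbit under $\widehat{\GL}_n$ (see \cite[\S2.1]{CHT}). The same holds for any group over $\Gamma$.

(b) The closed subspace $X^\loc\subset\fX^\loc\times\widehat T$ is equidimensional of dimension $n^2|S|+dn(n+1)/2$. It is smooth at every point where $\rho_v$ is trianguline of regular parameter $\iota^{-1}(\delta_v)$ for $v|p$, and $\mathrm{Hom}_{G_v}(\rho_v,\rho_v(1))=0$ for $v\nmid p$ (\cite[Thm.~2.6]{BHS}, \cite[\S1.3]{BLGGT}).

\subsection{Large lifts and dual Selmer groups}

\begin{lemm}\label{examples}
A lift $r$ is large in each of the following cases.
\begin{itemize}
\item[(i)] The semisimple elements of $\rhobar(G_{F(\zeta_p)})$ span $M_n(k)$. This holds if that group is adequate, in particular if it is irreducible and $p>2n+1$ \textup{\cite[Appendix]{Th1}}.
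\item[(ii)] Some element of $\rhobar(G_{F(\zeta_p)})$ has distinct eigenvalues, and $\rho|_{G_{F_1(\zeta_{p^\infty})}}$ is irreducible.
\item[(iii)] The representation $\rhobar^{\rm ss}|_{G_{F(\zeta_p)}}$ is not scalar, and the Zariski closure of the image of $\rho$ contains $\mathrm{SL}_n$.
\end{itemize}
\end{lemm}

\begin{proof}
Every element of $\rhobar(G_{F(\zeta_p)})$ of order prime to $p$ lies in $\rhobar(\Gamma^1)$. So (i) follows from Nakayama's lemma. In case (ii), choose $\gamma\in\Gamma^1$ such that $\rhobar(\gamma)$ has distinct eigenvalues. The matrices $\rho(\gamma h)$, $h\in G_{F_1(\zeta_{p^\infty})}$, span $M_n$, and each is a combination of its projectors $e_\alpha$. In case (iii), the projective image of $\rhobar^{\rm ss}|_{G_{F(\zeta_p)}}$ is not a $p$-group, so some $e_\alpha(\rho(\gamma))$ with $\gamma\in\Gamma^1$ is not scalar. The span of the projectors also contains $1$ and is stable under conjugation by $\mathrm{SL}_n$. It is therefore $M_n$.
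\end{proof}

Let $\Lambda$ be a group over $\Gamma$ and $r$ a lift to $\Lambda$ over $R\in\mathcal C$. Let $Q$ be a family of pairs $(\gamma,\alpha)$, with $\gamma\in\Lambda^1$ and $\alpha$ an eigenvalue of $\rhobar(\gamma)$. For a finitely generated $R$-module $N$ put
\[\Sel_Q(r,N)=\big\{[\xi]\in H^1(\Lambda,\ad\,r(1)\otimes_RN):\ \tr\big(e_\alpha(\rho(\gamma))\,\xi(\gamma)\big)=0\text{ for }(\gamma,\alpha)\in Q\big\}.\]
Coboundaries satisfy these conditions. We write $\Sel(r,N)$ when $Q$ consists of all pairs.

\begin{lemm}\label{uniform}
\textup{(i)} There is a finite $Q$ with $\Sel_Q(r,N)=\Sel(r,N)$ for all $N$.

\textup{(ii)} Let $\fp$ be a prime of $R$ such that $\Sel(r,R/\fp)$ is a torsion $R/\fp$-module. Then some $\lambda\notin\fp$ kills $\Sel(r,N)$ for all $N$.
\end{lemm}

\begin{proof}
Write $\Lambda$ as a quotient of a free profinite group of rank $m$. Put $C^0=M_n(R)$ and $C^1=M_n(R)^m$. Cocycles on the free group are the elements of $C^1\otimes N$. The condition of descending to $\Lambda$ and the trace conditions are given by $R$-linear forms on $C^1$ which do not depend on $N$. Finitely many of these forms generate the others. This proves (i), and gives a complex $C^0\to C^1\to C^2$ of finite free modules, with differential $\partial$, such that $\Sel(r,N)=H^1(C^\bullet\otimes N)$.

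In (ii) this complex is exact at $C^1$ over the residue field of $\fp$. Clearing denominators in a homotopy, we get an endomorphism $u=\partial h+h'\partial$ of $C^1$ with $\lambda=\det u\notin\fp$. For every $N$ it sends cocycles to coboundaries. By the Cayley--Hamilton theorem, so does $\lambda$.
\end{proof}

\begin{lemm}\label{kernel}
Suppose that $\lambda M_n(R)$ lies in the span of the $e_\alpha(\rho(\gamma))$, $\gamma\in\Lambda^1$. If $[\xi]\in\Sel(r,N)$ and $h\in\Lambda^1$ satisfies $\rho(h)=1$, then $\lambda\xi(h)=0$.
\end{lemm}

\begin{proof}
Subtracting the conditions at $h\gamma$ and at $\gamma$ gives $\tr(e_\alpha(\rho(\gamma))\xi(h))=0$.
\end{proof}

\begin{lemm}\label{charzero}
If $r$ is a large lift to $\Lambda$ over $\cO$, then $\Sel(r,\cO)$ is torsion.
\end{lemm}

\begin{proof}
Let $H$ be the image of $\Lambda^0$ under $\rho\oplus\varepsilon$, let $\mathfrak h$ be its Lie algebra, and put $W=\ad\,\rho(1)\otimes L$. By Lemma \ref{kernel} it suffices to show $H^1(H,W)=0$. By Lazard's theorem this group embeds in $H^1(\mathfrak h,W)$. Since $\rho$ is irreducible, $\mathfrak h$ is reductive and $W$ is semisimple. So it suffices to show $W^{\mathfrak h}=0$.

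Otherwise two simple constituents of $\rho|_{\mathfrak h}$ differ by $d\varepsilon$. The group $H$ permutes the constituents transitively and fixes $d\varepsilon$. Hence this finite set is stable under twisting by $d\varepsilon\neq0$, which is impossible.
\end{proof}

\subsection{Taylor--Wiles systems}

Fix a non-principal ultrafilter on $\mathbb N$; the words ``almost all'' refer to it. A \emph{Taylor--Wiles system} is a finite family $Q=(\gamma_v,\alpha_v)_{v}$ of pairs for $\Gamma$, together with sets $Q_m=\{v_m\}_{v\in Q}$, $m\in\mathbb N$, of distinct places outside $S$ and split in $F$. We require that suitable Frobenius elements at places $\tilde v_m|v_m$ converge to $\gamma_v$ in $\Gamma$. Then the norm of $v_m$ tends to $1$ in $\Z_p$, and we take it to be $1$ modulo $p$ for all $m$. By Chebotarev's theorem, every finite family of pairs underlies a Taylor--Wiles system.

The subgroups of $\Gamma_{S\cup Q_m}$ fixing $F_1$ are pro-$p$ groups with a bounded number of generators. Let $P_{m,j}$ be their Frattini series. The groups $\Gamma_{S\cup Q_m}/P_{m,j}$ have bounded order for fixed $j$. Let $\Gamma_Q$ be the inverse limit over $j$ of their ultraproducts. It is a group over $\Gamma$ and receives the $G_v$, $v\in S$. For $v\in Q$, Frobenius elements and generators of tame inertia define commuting elements $\Phi_v,\Sigma_v\in\Gamma_Q$.

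A \emph{$Q$-lift} over $B\in\mathcal C$ is a lift to $\Gamma_Q$ such that
\begin{equation}\label{TW}
\rho(\Sigma_v)=1+s_v\,e_{\alpha_v}(\rho(\Phi_v))\qquad\text{with }s_v\in\fm_B,\text{ for all }v\in Q.
\end{equation}
Framed $Q$-lifts are represented by an $R^\loc$-algebra $R_Q^\square\in\mathcal C$, with rigid space $\fX_Q^\square$. The locus $s=0$ is $\fX^\square$. Over a finite ring, a $Q$-lift amounts to a lift to $G_{F^+,S\cup Q_m}$ satisfying \eqref{TW}, for almost all $m$. Put
\[g=n^2+|Q|-dn(n-1)/2.\]

\begin{lemm}\label{obstruction}
Let $B'\to B$ be a surjection of finite rings in $\mathcal C$ with square-zero kernel $N$. Let $r$ be a framed $Q$-lift over $B$ with $s_vN=0$ for all $v\in Q$, and fix lifts to $B'$ of its local components. The obstruction to extending $r$ to a framed $Q$-lift over $B'$ with these local components lies in $\Sel_Q(r,N^\vee)^\vee$, and is functorial in $B'\to B$. If it vanishes, the solutions form a torsor under a module of length at most $g\,\ell(N)+\ell(\Sel_Q(r,N^\vee))$.
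\end{lemm}

Here $\Gamma_Q$ acts on $W=\ad\,r\otimes N$ through $\Gamma$, and $\Sel_Q$ is formed with $\Gamma$.

\begin{proof}
We work with $G_{F^+,S\cup Q_m}$ for almost all $m$. At $v_m$, the lifts to $B'$ satisfying \eqref{TW} are given by arbitrary lifts of $\rho(\Phi_v)$ and $s_v$. They form a torsor under the module $\mathcal L_v$ of cocycles whose value at $\Sigma_v$ lies in $Ne_{\alpha_v}(\rho(\Phi_v))$. Its length is $(n^2+1)\ell(N)$. Its orthogonal under local duality consists of the unramified classes satisfying the trace condition at $\Phi_v$. Let $\mathcal L_v^\bullet$ be the subcomplex $C^0\to\mathcal L_v$ of the local cochains. Let $C$ be the mapping fibre of
\[C^\bullet(G_{F^+,S\cup Q_m},W)\longrightarrow\bigoplus_{v\in S}C^\bullet(G_v,W)\oplus\bigoplus_{v\in Q}C^\bullet(G_{v_m},W)/\mathcal L_v^\bullet.\]
As in \cite[\S2.2]{CHT}, a set-theoretic lift defines a functorial obstruction in $H^2(C)$, and the solutions form a torsor under $Z^1(C)$. By Poitou--Tate duality, $H^2(C)$ is dual to $\Sel_Q(r,N^\vee)$ and $H^3(C)$ is dual to $H^0(\Gamma,W^\vee(1))$.

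We have $H^0(C)=0$, so $\ell(Z^1)=\ell(H^1)+n^2\ell(N)$. Each complex conjugation has invariants of length $\frac{n(n-1)}2\ell(N)$ on $W$. The Euler characteristic formulas now give
\begin{equation}\label{euler}
\ell(Z^1(C))-\ell(H^2(C))+\ell(H^3(C))=g\,\ell(N).\qedhere
\end{equation}
\end{proof}

\begin{lemm}\label{dimension}
Let $Z\to\fX^\loc$ be a morphism, with $Z$ equidimensional. At a point where $\rho$ is irreducible, $\fX^\square\times_{\fX^\loc}Z$ has dimension at least $\dim Z+n^2-dn(n-1)/2$.
\end{lemm}

\begin{proof}
Use the same complex with $Q=\emptyset$ and $N=L$. The completed local ring of $\fX^\square$ has a presentation over that of $\fX^\loc$ with $\dim Z^1(C)$ variables and at most $\dim H^2(C)$ relations. Since $\rho\not\simeq\rho(1)$, we have $H^3(C)=0$. Now apply \eqref{euler}.
\end{proof}

\subsection{A Hensel lemma}

\begin{prop}\label{hensel}
Let $B\in\mathcal C$ be an $R^\loc$-algebra, $\lambda\in B$ a non-zero-divisor and $J\subset\fm_B$ an ideal. Let $r^{(0)}$ be a framed lift to $\Gamma$ over $B/\lambda^2J$ whose local components are given by $R^\loc\to B$. Let $Q$ be a Taylor--Wiles system such that $\lambda$ kills $\Sel_Q(r^{(0)},N)$ for all $B/\lambda^2J$-modules $N$ of finite length. Then there is a framed $Q$-lift over $B$, with the local components given by $R^\loc\to B$, which is congruent to $r^{(0)}$ modulo $\lambda J$.
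\end{prop}

\begin{proof}
Put $J_j=\fm_B^jJ$. We construct solutions $r^{(j)}$ over $B/\lambda^2J_j$ with $r^{(j+1)}\equiv r^{(j)}$ modulo $\lambda J_j$. Their limit is the required lift.

Given $r^{(j)}$, consider the square-zero extensions
\[E':\ B/\lambda^3J_{j+1}\to B/\lambda^2J_j,\qquad\qquad E:\ B/\lambda^2J_{j+1}\to B/\lambda J_j.\]
Division by $\lambda^2$ and by $\lambda$ identifies both kernels with $N=J_j/\lambda J_{j+1}$. The natural morphism $E'\to E$ induces multiplication by $\lambda$ on $N$. The ideal $\lambda\fm_B$ kills $N$, and $r^{(j)}\equiv r^{(0)}$ modulo this ideal. So $s_vN=0$, and Galois acts on $\ad\otimes N$ through $r^{(0)}$.

Let $\bar N$ be a finite quotient of $N$. Push out both extensions along $N\to\bar N$, and divide all the rings by a power of $\fm_B$ large enough to meet neither copy of $\bar N$. We get a morphism of square-zero extensions of finite rings, inducing $\lambda$ on $\bar N$. By Lemma \ref{obstruction}, the obstruction for the second is $\lambda$ times the obstruction for the first. Hence it is zero.

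Thus every finite quotient of $B/\lambda^2J_{j+1}$ carries a solution which agrees with $r^{(j)}$ modulo $\lambda J_j$. These solutions form an inverse system of non-empty finite sets. Any element of the limit serves as $r^{(j+1)}$.
\end{proof}

\subsection{Interpolation between two large lifts}

Call a finite extension $F'^+/F^+$ \emph{admissible} if it is totally real, it is a tower of solvable Galois extensions, the places of $S$ split completely in it, and $G_{F'^+}\to\Gamma$ is surjective. Our hypotheses then hold for $F'=FF'^+$, and a prime will denote objects attached to $F'^+$.

By surjectivity, we may choose the decomposition groups above $v\in S$ so that their maps to $\Gamma$ all equal $G_v\to\Gamma$. Then $\fX'^\loc$ and $X'^\loc$ are powers of $\fX^\loc$ and $X^\loc$. Restriction gives a morphism $\fX^\square\to\fX'^\square$ over the diagonal.

\begin{theo}\label{interpolation}
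Let $Z$ be a connected normal rigid space which is an increasing admissible union of affinoids, with a morphism to $\fX^\loc$. Put $Y=\fX^\square\times_{\fX^\loc}Z$, and let $y_0,y_1\in Y(L)$ be points whose lifts $r_0,r_1$ are large. Then there are an admissible extension $F'^+$, a Taylor--Wiles system $Q$ for $F'^+$, a reduced irreducible affinoid $V$ and a morphism
\[V\longrightarrow\fX'^\square_Q\times_{\fX'^\loc}Z\]
with the following properties.
\begin{itemize}
\item[(i)] A closed subspace $V^0\subset V$ is isomorphic to an open subspace of $Y$ containing $y_0$ and $y_1$. On $V^0$ the morphism is restriction to $F'^+$.
\item[(ii)] The length of $\Sel_Q(r_0|_{\Gamma'},\cO/\varpi^j)$ is bounded independently of $j$.
\end{itemize}
\end{theo}

\begin{proof}
\emph{Step 1: adjoining two generic matrices.} Let $R=R^\square[[X]]$, where $X$ stands for the entries of two $n\times n$ matrices $X_1,X_2$. Let $\Lambda\subset\cG_n(R)\times\Gamma$ be the closed subgroup generated by the graph of the universal lift and by the elements $1+X_1,1+X_2$ of $\GL_n(R)$. Then $\Lambda=\mathcal H\rtimes\Gamma$, where $\mathcal H$ consists of matrices congruent to $1$ modulo $(X)$. Let $\mathbf r$ be the tautological lift to $\Lambda$.

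Let $\fp_0,\fp_1\subset R$ be the primes given by $X=0$ and the points $y_0,y_1$. Let $\fp_2=\fm_{R^\square}R$. We claim that for $i=0,1,2$:
\begin{itemize}
\item the projectors $e_\alpha$ of the elements of $\Lambda^1$ span $M_n$ over the residue field of $\fp_i$;
\item the $R/\fp_i$-module $\Sel(\mathbf r,R/\fp_i)$ is torsion.
\end{itemize}
For $i=0,1$ this is largeness together with Lemma \ref{charzero}.

For $i=2$ the residue field is $E=\mathrm{Frac}\,k[[X]]$. The image of $\Lambda^1$ is Zariski dense in $\GL_{n,E}$. Indeed, its closure contains the maximal torus generated by $1+X_1$. So it is generated by this torus, root subgroups and Weyl elements, and is defined over $\overline{k(X_1)}$. It also contains the point $1+X_2$, which is generic over that field.

Since $r_0$ is large, some projector has rank strictly between $0$ and $n$. The span of the projectors is stable under conjugation and contains $1$. As $p\nmid 2n$, it is $M_n(E)$. Now let $[\xi]\in\Sel(\mathbf r,R/\fp_2)$. Summing over $\alpha$ gives $\tr\,\xi=0$ on $\Lambda^1$. By Lemma \ref{cocycle}, $\xi|_{\Lambda^1}$ is a coboundary over $E$. So its class comes from $H^1(\Lambda/\Lambda^1,E(\delta_{F/F^+}\varepsilon))$. This group vanishes, since $\Lambda/\Lambda^1$ is abelian and the character is non-trivial ($\zeta_p\notin F$). The claim follows.

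By Lemma \ref{uniform}(ii) and prime avoidance, there are $\lambda_1,\lambda_2\notin\fp_0\cup\fp_1\cup\fp_2$ such that $\lambda_1M_n(R)$ lies in the span of the projectors and $\lambda_2$ kills every $\Sel(\mathbf r,N)$. Choose a presentation
\[R^\square=P/(f_1,\dots,f_l),\qquad P=R^\loc[[t_1,\dots,t_h]],\]
and lift $\lambda_1\lambda_2$ to $\lambda\in P[[X]]$.

\emph{Step 2: the affinoid.} The space $Y$ is the locus $f_1=\dots=f_l=0$ in $Z\times\U^h$. Choose a connected affinoid open $U\subset Z\times\U^h$ containing $y_0$ and $y_1$. The elements of $\fm_P$ are bounded on $U$ by some $c<1$.

Since $\lambda_1\lambda_2\notin\fp_2$, we can write $\lambda\equiv\lambda_0(X)$ modulo $\fm_P$, with $\lambda_0\in\cO[[X]]$ non-zero modulo $\varpi$. The supremum of $|\lambda_0|$ on the open polydisc is $1$. Choose a point $A$ of this polydisc with $|\lambda_0(A)|^2>c$. On $U\times\{A\}$ we then have $|\lambda|=|\lambda_0(A)|$, and $|f_i|^e\leq|\varpi\lambda^{2e}|$ for all $i$ and some integer $e\geq1$. Let $\mathbb B$ be a closed polydisc of radius less than $1$ containing $0$ and $A$. Consider the rational domains
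\[V_M=\big\{|f_i|^e\leq|\varpi\lambda^{2e}|\text{ for all }i,\quad|\varpi|^M\leq|\lambda|\big\}\subset U\times\mathbb B.\]

For $M$ large, $V_M$ contains the connected space $U\times\{A\}$. For $j=0,1$ it also contains the part of $\{y_j\}\times\mathbb B$ where $|\lambda|\geq|\varpi|^M$. As $M$ grows, these parts exhaust the complement of $\lambda=0$ in $\{y_j\}\times\mathbb B$, which is connected and contains $(y_j,0)$ and $(y_j,A)$. So for $M$ large, $(y_0,0)$ and $(y_1,0)$ lie in one connected component $V$ of $V_M$. It is normal, hence irreducible. Let $V^0\subset V$ be the locus $f_i=0$, $X=0$. It is open in $Y$.

Let $\fm$ be the maximal ideal of $P[[X]]$. Choose $\nu$ such that $|b/\lambda^2|<1$ on $V$ for all $b\in\fm^\nu$. Put $I=(f_1,\dots,f_l)+(X)\fm^\nu$, with generators $b_1,\dots,b_u$. Then the $b_i/\lambda^2$ are topologically nilpotent in $\cO(V)$. Let $B\in\mathcal C$ be the image of
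\[P[[X]][[w_1,\dots,w_u]]\longrightarrow\cO(V),\qquad w_i\longmapsto b_i/\lambda^2,\]
and let $J\subset B$ be generated by the $w_i$. Then $B$ is a domain, $IB=\lambda^2J$, and $J$ vanishes on $V^0$.

\emph{Step 3: base change.} Put $\bar R=P[[X]]/I$, a quotient of $R$. The image $H$ of $\mathcal H$ in $\GL_n(\bar R)$ is a finite $p$-group, and $\mathbf r\otimes\bar R$ factors through $H\rtimes\Gamma$. Proposition \ref{embedding} gives an admissible $F'^+$ and a surjection $\psi:\Gamma'\to H\rtimes\Gamma$. Since $\psi$ is surjective, we can choose the decomposition groups above $S$ so that $\psi$ restricts on them to the maps $G_v\to\Gamma$. Then $r^{(0)}=\mathbf r\circ\psi$, with the universal matrices $g_v$, is a framed lift to $\Gamma'$ over $\bar R$. Its local components are given by the diagonal map $R'^\loc\to R^\loc\to\bar R$.

Let $N$ be a finitely generated $\bar R$-module and $[\xi]\in\Sel(r^{(0)},N)$. By Lemma \ref{kernel}, $\lambda_1\xi$ vanishes on $\ker\psi$. It is therefore a cocycle on $H\rtimes\Gamma$, whose inflation to $\Lambda$ lies in $\Sel(\mathbf r,N)$. Hence $\lambda\xi$ is a coboundary. By Lemma \ref{uniform}(i) there is a Taylor--Wiles system $Q$ for $F'^+$ such that $\lambda$ kills $\Sel_Q(r^{(0)},N)$ for all such $N$. This gives (ii), because $\lambda(y_0,0)\neq0$ and $\Gamma'$ is topologically finitely generated.

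Finally apply Proposition \ref{hensel} over $F'^+$. We get a framed $Q$-lift over $B$, and so the required morphism from $V$. It is congruent to $r^{(0)}$ modulo $J$, which gives (i).
\end{proof}

\section{The Hecke--Taylor--Wiles variety}\label{sec3}

We use the following facts (\cite[Cor.~5.3, Thm.~5.4]{La}, \cite[\S1]{NT1}). Every automorphic representation $\pi$ of $G$ has an associated semisimple Galois representation $\rho_\pi$, de Rham with the expected weights. It satisfies local-global compatibility, including monodromy, at all split places. If $\rho_\pi$ is irreducible, the base change of $\pi$ to $\GL_{n,F}$ is cuspidal. Conversely, a regular algebraic conjugate self-dual cuspidal representation of $\GL_{n,F}$ unramified outside $S$ descends to a representation of $G$ which is unramified outside $S$ and has the same components at split places.

\subsection{Construction}

Let $\fm$ be the maximal ideal of the Hecke algebra attached to $\rhobar^{\rm ss}$. Let $M$ be the $\cO$-dual of the completed cohomology $\widehat S(U^p,\cO)_\fm$, and let $K_p$ be the standard maximal compact subgroup at $p$. Fix a Taylor--Wiles system $Q$ and put $S_Q=\cO[[s_v:v\in Q]]$.

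Fix $m$ and $v\in Q_m$. Let $a$ be the multiplicity of the eigenvalue $\alpha_v$, and let $\Delta_v$ be the maximal $p$-quotient of $k(v)^\times$. Let $U_{0,v}$ be the parahoric subgroup of type $(a,n-a)$. Let $U_{1,v}$ be the kernel of the map $U_{0,v}\to\Delta_v$ given by the determinant of the first block. We let $1+s_v$ act as the generator of $\Delta_v$ corresponding to $\Sigma_v$.

The normalized operators $[U_{1,v}\,\mathrm{diag}(\varpi_v1_j,1_{n-j})\,U_{1,v}]$, $1\leq j\leq a$, commute with each other and with $\Delta_v$. They are the coefficients of a polynomial $P_v(t)$ of degree $a$. The $U_{1,v}$-invariants of an admissible representation are isomorphic to the corresponding invariants of its Jacquet module for $\GL_a\times\GL_{n-a}$, and there $P_v$ is the Hecke polynomial of the first factor (see \cite[\S5]{Th1}). Let $M_m$ be the dual of completed cohomology with level $U_{1,v}$ at each $v\in Q_m$, localized at $\fm$ and at the congruences $P_v\equiv(t-\alpha_v)^a$. It is finite projective over $\cO[\prod\Delta_v][[K_p]]$.

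\begin{lemm}\label{level}
We have $M_m/(s_v)_v\simeq M$. If $\pi$ contributes to $M_m$, then $\rho_\pi$ satisfies \eqref{TW}, with $s_v$ acting through the corresponding character of $\Delta_v$.
\end{lemm}

\begin{proof}
We treat one place $v$, keeping any level at the others. Let $W$ be the $\fm$-part of the space of mod $p$ forms with Iwahori level at $v$. The norm $q$ of $v$ is $1$ in $k$, so the Iwahori--Hecke algebra acts through $k[\Z^n]\rtimes\mathfrak S_n$. By local-global compatibility, $W$ is a sum of generalized eigenspaces for $\Z^n$, indexed by the orderings of the eigenvalues of $\rhobar(\Phi_v)$. Let $W'$ be the sum of those with $\alpha_v$ in the first $a$ positions. Then $W$ is induced from $W'$, so the projection
\[W^{\mathfrak S_n}\longrightarrow(W')^{\mathfrak S_a\times\mathfrak S_{n-a}}\]
is bijective. As $q+1$ is a unit, these are the forms of hyperspecial level and the localized forms of level $U_{0,v}$. The same projection is therefore bijective over $\cO$. This proves the first assertion, and the second when $\Delta_v$ acts trivially.

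Suppose that $\Delta_v$ acts by $\chi\neq1$, and extend $\chi$ to $F_{\tilde v}^\times$ with trivial reduction. The Jacquet module of $\pi_v$ has a constituent $(\pi_1\otimes\chi\circ\det)\otimes\pi_2$, where $\pi_1,\pi_2$ are spherical and the Satake parameters of $\pi_1$ reduce to $\alpha_v$. The two factors have disjoint inertial supports, so $\pi_v$ is induced from this constituent. Its parameter has no monodromy, and \eqref{TW} follows.
\end{proof}

In particular the ranks of the $M_m$ are bounded. We patch them along the ultrafilter as in \cite{CEG}, \cite[\S9]{Sc}: take the ultraproduct of their coinvariants for each open ideal of $S_Q$ and each open subgroup of $K_p$, then pass to the limit. The result is a finite projective $S_Q[[K_p]]$-module $M_Q$ with $M_Q/(s_v)_v=M$. It has commuting actions of $G(F^+\otimes\Q_p)$ and of $R_Q^\ps\widehat\otimes S_Q$, where $R_Q^\ps$ is the analogue of $R^\ps$ for $\Gamma_Q$. Let $\Pi_Q$ be the dual Banach representation.

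\begin{defi}
The \emph{Hecke--Taylor--Wiles variety} $X_Q\subset\fX_Q^\ps\times\U^Q\times\widehat T$ is the reduced support of the Jacquet--Emerton module of $\Pi_Q$, defined as in \cite[\S3.2]{BHS}. We write $X_Q^\irr$ for its irreducible locus, and $X_Q^\square$ for its reduced inverse image in $\fX_Q^\square\times\widehat T$.
\end{defi}

We have $X_\emptyset=\cE$, and we put $\cE^\square=X_\emptyset^\square$. By Lemma \ref{level}, the identities
\[\tr\big(\gamma\,(\Sigma_v-1-s_ve_{\alpha_v}(\Phi_v))\big)=0\]
hold in the Hecke algebras at finite level, hence on $M_Q$. So \eqref{TW} holds at every point of $X_Q^\irr$. By \S\ref{lifts}(a), the map $X_Q^\square\to X_Q$ is smooth of relative dimension $n^2(1+|S|)$ over $X_Q^\irr$.

\subsection{Density of classical points}\label{density}

The proofs of \cite[Prop.~3.7, \S3.3]{BHS}, and the representation-theoretic part of the proof of \cite[Thm.~3.18]{BHS}, use only the properties of $M_Q$ listed above. They give the following.
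\begin{itemize}
\item[(P1)] The space $X_Q$ is equidimensional of dimension $|Q|+nd$, and finite over a Fredholm hypersurface in $\U^Q\times\mathcal W\times\mathbb G_m$. Its fibre at $s=0$ is $\cE$.
\item[(P2)] On a given affinoid of $X_Q$, every point whose weight is algebraic and sufficiently regular dominant is \emph{very classical}. This means that its eigenspace in $\Pi_Q$ contains the locally algebraic representation attached to $\delta$, whose smooth part is an irreducible unramified principal series, and that $\iota^{-1}(\delta)$ is regular and numerically non-critical.
\item[(P3)] Very classical points are Zariski dense, and accumulate at every point of algebraic weight.
\end{itemize}

Local-global compatibility at $p$ needs a separate argument, since $R^\loc$ does not act on $M_Q$. For a dominant algebraic weight $\kappa$, let $M_Q(\kappa)$ be the finite free $S_Q$-module patched from forms of weight $\kappa$ and level $K_p$. Let $\mathbb T$ be the algebra of endomorphisms generated by $R_Q^\ps$, $S_Q$ and integral multiples of the spherical Hecke operators above $p$. Let $\mathbb T_m$ be its analogue at level $Q_m$, which is reduced.

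\begin{lemm}\label{crystalline}
Let $y:\mathbb T\to\cO$ be a point with $\rho_y$ irreducible, and let $v|p$. Then $\rho_y|_{G_v}$ is crystalline, with the Hodge--Tate weights attached to $\kappa$. The characteristic polynomial of its linearized Frobenius is the Hecke polynomial at $v$.
\end{lemm}

\begin{proof}
Fix $j$. For almost all $m$, the reduction of $y$ modulo $p^j$ comes from a homomorphism $y_m:\mathbb T_m\to\cO/p^j$. Let $A_m$ be the image of $\mathbb T_m[G_F]$ in $\prod_\pi\mathrm{End}(\rho_\pi)$. Under left multiplication it is a lattice in a crystalline representation of $G_v$, with weights in a fixed interval. The map
\[A_m\longrightarrow\{\text{functions }G_F\to\cO/p^j\},\qquad b\longmapsto\big(\gamma\mapsto y_m(\tr\,\gamma b)\big)\]
has image the span of the translates of $\tr\,\rho_y$ modulo $p^j$. Let $A$ be the order spanned by the image of $\rho_y$. The analogous map from $A$ has the same image. Its kernel lies in $p^{j-c}A$, with $c$ independent of $j$, because the trace form is non-degenerate. So $A/p^{j-c}$ is a quotient of $A_m$.

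By Liu's theorem \cite[Thm.~1.0.2]{Li}, a lattice is crystalline if all its reductions are quotients of crystalline lattices with weights in a fixed interval. Hence $\rho_y|_{G_v}$ is crystalline with weights in this interval.

Let $\mathbb T'$ be the normalization of an irreducible component of $\mathbb T$ through $y$. It is finite and torsion-free over $S_Q$. Let $\Omega$ be the irreducible locus in its rigid space. It is connected and carries the Azumaya algebra of \S\ref{lifts}(a), a family of representations with fibres $\rho_z^{\oplus n}$. By \cite[Thm.~C]{BC}, $D_{\rm cris}$ of this family is locally free and commutes with specialization. So the Hodge--Tate weights are constant on $\Omega$, and the coefficients of the Frobenius polynomial are analytic. They are bounded by weak admissibility. By the Riemann extension theorem \cite{Ba} and \cite[7.3.6]{dJ}, they belong to $\mathbb T'[1/p]$.

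It now suffices to check the remaining assertions at the points $z\in\Omega$ where all $1+s_v$ are roots of unity, since these are Zariski dense in $\mathrm{Spec}\,\mathbb T'$. The fibre of $M_Q(\kappa)$ at such a value of $s$ is a limit of spaces of classical forms of one fixed dimension. Thus $z$ is the limit along the ultrafilter of eigensystems of automorphic representations $\pi_m$, defined over a fixed finite extension of $L$. Choosing lattices, we get $\rho_z$ as the limit of the $\rho_{\pi_m}$. The assertions hold for the $\rho_{\pi_m}$. They pass to the limit, since the crystalline lifts of given weights are parametrized by a quotient of the lifting ring over which $D_{\rm cris}$ is defined \cite{Ki}.
\end{proof}

\begin{prop}\label{trianguline}
On a dense Zariski open subset of $X_Q^\irr$, the representation $\rho|_{G_v}$ is trianguline of regular parameter $\iota^{-1}(\delta_v)$ for all $v|p$. Consequently the part of $X_Q^\square$ over $X_Q^\irr$ maps to $X^\loc$.
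\end{prop}

\begin{proof}
By Lemma \ref{crystalline} and numerical non-criticality, the first assertion holds at the very classical points of $X_Q^\irr$, where the triangulation is moreover strict. These points are dense by (P3). The Brauer--Severi variety of the Azumaya algebra is smooth and proper over $X_Q^\irr$, and carries a family of representations with fibres $\rho$. By \cite[Cor.~6.3.10]{KPX}, a family which is strictly trianguline with given parameters on a Zariski dense set is trianguline with those parameters on a dense Zariski open set. This gives the first assertion. The second follows, because $X_Q^\square$ is smooth over $X_Q^\irr$ and $X^\loc$ is closed.
\end{proof}

\subsection{Irreducible components}

\begin{theo}\label{components}
Let $x=(r,\delta)\in\cE^\square(L)$ with $r$ large. Let $Q$ be a Taylor--Wiles system such that the length of $\Sel_Q(r,\cO/\varpi^j)$ is bounded. Then the completion of $\fX_Q^\square\times_{\fX^\loc}X^\loc$ at $x$ has a closed embedding over $X^\loc$ into a completion of $X^\loc\times\U^g$. It identifies the completion of $X_Q^\square$ with a union of irreducible components.

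If $X^\loc$ is smooth at the image of $x$, then $X_Q^\square$ and $\fX_Q^\square\times_{\fX^\loc}X^\loc$ have the same completion at $x$.
\end{theo}

Such a $Q$ exists by Lemmas \ref{uniform} and \ref{charzero}, so this proves Theorem \ref{patched}.

\begin{proof}
Apply Lemma \ref{obstruction} to the dual numbers over $\cO/\varpi^j$ and let $j$ tend to infinity. The relative tangent space of $\fX_Q^\square\to\fX^\loc$ at $r$ then has dimension at most $g$, which gives the embedding. By Proposition \ref{trianguline}, $X_Q^\square$ lies in the fibre product near $x$. By (P1) it contains $x$, and near $x$ it is equidimensional of dimension
\[|Q|+nd+n^2(1+|S|)=n^2|S|+dn(n+1)/2+g=\dim(X^\loc\times\U^g).\]
Both spaces are reduced, so both assertions follow.
\end{proof}

\section{Application to eigenvarieties}\label{sec4}

\subsection{Solvable base change}

Let $F'^+$ be admissible. Let $\cE'$ be the eigenvariety of $G\times_{F^+}F'^+$, with level $U_v$ at the places above $v\in S$, $v\nmid p$, and hyperspecial level outside $S$. Restriction of determinants and the diagonal map on characters define a closed immersion
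\[\beta:\fX^\ps\times\widehat T\longrightarrow\fX'^\ps\times\widehat T'.\]

\begin{lemm}\label{basechange}
Let $y=(\rho,\delta)\in\fX^\ps\times\widehat T$ with $\rho$ irreducible.

\textup{(i)} If $y\in\cE$, then $\beta(y)\in\cE'$.

\textup{(ii)} If $\beta^{-1}(\cE')$ has dimension at least $nd$ at $y$, then $y\in\cE$.
\end{lemm}

\begin{proof}
The restriction $\rho|_{G_{F'}}$ is irreducible. By solvable base change and descent \cite[Lem.~4.2.2]{CHT}, it is automorphic if and only if $\rho$ is. The two automorphic representations are then unramified outside $S$, and have the same components above $S$ because $S$ splits completely. By the facts recalled at the start of Section \ref{sec3}, a very classical $y\in\cE$ has $\beta(y)\in\cE'$, and $y\in\cE$ whenever $\beta(y)$ is very classical. Now (i) follows from (P3).

For (ii), let $C$ be an irreducible component of $\beta^{-1}(\cE')$ through $y$, of dimension at least $nd$. By (P1) for $\cE'$, it is finite over a Fredholm hypersurface in $\mathcal W\times\mathbb G_m$. By dimension, it surjects onto an irreducible component of this hypersurface. As in \cite[Cor.~3.12]{BHS}, its image in $\mathcal W$ is Zariski open, so it contains a point of algebraic weight.

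Near this point $C$ is finite over an open subset of $\mathcal W$ of the same dimension. By (P2), the points whose image under $\beta$ is very classical accumulate there. So those with irreducible Galois representation are Zariski dense in $C$. They lie in $\cE$, and therefore $C\subset\cE$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{defi}
An irreducible component of $X^\loc$ is \emph{automorphic} if it contains a smooth point of $X^\loc$ which is the image of a large point of $\cE^\square$. We let $X^\aut$ be the union of the automorphic components.
\end{defi}

Let $x\in\cE^\square$ be large. The condition $\mathrm{Hom}_{G_v}(\rho,\rho(1))=0$, for $v\in S$ prime to $p$, is Zariski open on $\cE^\irr$. It holds at very classical points, since cuspidal representations are generic \cite[Lem.~1.3.2]{BLGGT}. Largeness is also an open condition. By Proposition \ref{trianguline} and \S\ref{lifts}(b), $x$ is therefore in the closure of the set of large points of $\cE^\square$ with smooth image. So its image lies in the closed subset $X^\aut$.

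Conversely, let $x_1=(r_1,\delta_1)\in\fX^\square\times\widehat T$ be large, with image on an automorphic component. Choose a large point $x_0\in\cE^\square$ whose image is a smooth point of $X^\loc$ on this component. After replacing $x_0$ by a Galois conjugate and enlarging $L$, both points are rational and their images lie on one geometric component. Let $Z$ be its normalization. Enlarging $L$ again, lift $x_0,x_1$ to points $y_0,y_1\in Y(L)$, where $Y=\fX^\square\times_{\fX^\loc}Z$.

Theorem \ref{interpolation} gives $F'^+$, $Q$ and a morphism
\[\phi:V\longrightarrow\fX'^\square_Q\times_{\fX'^\loc}X'^\loc.\]
By Lemma \ref{basechange}(i), $\phi(y_0)\in\cE'^\square$. The space $X'^\loc$ is a power of $X^\loc$, so it is smooth at the image of $y_0$. By Theorem \ref{components}, the closed subspace $\phi^{-1}(X'^\square_Q)$ contains the formal neighbourhood of $y_0$. Since $V$ is irreducible, $\phi(V)\subset X'^\square_Q$.

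On $V^0$ we have $s=0$. By (P1), the image of $V^0$ in $\fX^\ps\times\widehat T$ lies in $\beta^{-1}(\cE')$. By Lemma \ref{dimension}, the dimension of $V^0$ at $y_1$ is at least
\[n^2|S|+dn(n+1)/2+n^2-dn(n-1)/2=n^2(1+|S|)+nd.\]
The map $Y\to\fX^\square\times\widehat T$ is finite, and the framing accounts for $n^2(1+|S|)$ dimensions. Hence $\beta^{-1}(\cE')$ has dimension at least $nd$ at $(\rho_1,\delta_1)$. Lemma \ref{basechange}(ii) gives $(\rho_1,\delta_1)\in\cE$.\qed

\subsection{Proof of Theorem \ref{lifting}}

Shrink $U^p$ at the places of $S$ so that $\rho_0$ occurs in level $U^pK_p$, say in weight $\kappa$. Let $X^{\rm cr}\subset\fX^\loc$ be the reduced locus of lifts which are crystalline of the given weights above $p$. It is equidimensional of dimension $n^2|S|+dn(n-1)/2$ and smooth at $r_0$ (\cite{Ki}, \cite[Lem.~1.3.2]{BLGGT}). Let $Z$ be the normalization of a component containing $r_0$ and $r_1$, and apply Theorem \ref{interpolation}.

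Over $F'^+$, the rigid support of $M_Q(\kappa)$ is equidimensional of dimension $|Q|$. By Lemma \ref{crystalline}, its framed irreducible locus maps to $X'^{\rm cr}$. The proof of Theorem \ref{components} applies to these two spaces, since both dimensions have dropped by $n[F'^+:\Q]$. So the support contains the image of the formal neighbourhood of $y_0$, and hence the image of $V$. At $y_1$ we have $s=0$, so $\rho_1|_{G_{F'}}$ occurs in classical forms of weight $\kappa$. It is irreducible, and solvable descent shows that $\rho_1$ is automorphic.\qed

\section{Appendix}

\subsection{Embedding problems after solvable base change}

\begin{prop}\label{embedding}
Let $H$ be a finite $p$-group with a continuous action of $\Gamma$. There are an admissible extension $F'^+$ and a continuous surjection $\psi:G_{F'^+,S}\to H\rtimes\Gamma$ lifting the natural map to $\Gamma$, whose restriction to each decomposition group above $S$ is $H$-conjugate to the natural map to $\Gamma$.
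\end{prop}

\begin{proof}
By \cite[Lem.~4.1.2]{CHT}, a number field has a solvable Galois extension with prescribed finite Galois completions at finitely many places, linearly disjoint from a given finite extension. Surjectivity onto the groups below can be tested on a finite quotient, by Frattini's argument. So we can make admissible extensions with prescribed behaviour at finitely many places outside $S$, without losing surjectivity. We argue along the lower $p$-central series of $H$.

\emph{The first layer.} Suppose that $H$ is elementary abelian, with basis $(h_i)$. Let $K\ni\zeta_p$ be a finite Galois extension of $F^+$ such that $G_K$ acts trivially on $H$. Choose primes $\mathfrak P_i$ of $K$ above distinct places outside $S$ which split completely in $K$. By the Grunwald--Wang theorem there are characters $\chi_i:G_K\to\mathbb F_p$ which are trivial above $S$, ramified at $\mathfrak P_i$, and unramified at all other conjugates of the $\mathfrak P_j$.

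The corestriction of $\sum\chi_ih_i$ defines a homomorphism $G_{F^+}\to H\rtimes\Gamma$ with the required behaviour at $S$. It sends inertia at $\mathfrak P_i$ onto $\mathbb F_ph_i$, so it is surjective. An admissible extension removes its ramification outside $S$.

\emph{The other layers.} Let $W$ be a $\Gamma$-stable central elementary abelian subgroup contained in the Frattini subgroup of $H$. Suppose the problem solved for $H/W$ over a field $E$. Any lift to $H\rtimes\Gamma$ is surjective. Put $W'=W^\vee(1)$. By Poitou--Tate duality, the obstruction to a lift with the prescribed local behaviour is a linear form $o$ on $H^1(G_{E,S},W')$.

Over a finite extension $E'$, the obstruction becomes $o\circ\mathrm{cor}_{E'/E}$. When $E'/E$ is ramified outside $S$, one sees this by enlarging $S$ and prescribing unramified lifts at the added places. It therefore suffices to find an admissible $E_2\supset E$ such that $\mathrm{cor}_{E_2/E}$ vanishes on $H^1(G_{E_2,S},W')$.

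Let $K/E$ be the splitting field of $W'$. Choose an admissible $E_1\supset E$ with $p\mid[E_1:E]$. It is disjoint from $K$. By Chebotarev's theorem there is a finite set of places $w$ of $E_1$, outside $S$, such that every class in $H^1(G_{E_1,S},W')$ which is trivial at all $w$ is inflated from $\mathrm{Gal}(KE_1/E_1)=\mathrm{Gal}(K/E)$. Such a class is restricted from $E$, so $\mathrm{cor}_{E_1/E}$ kills it.

Now choose an admissible $E_2\supset E_1$ whose ramification indices at these $w$ are divisible by $p$. In a totally ramified local extension every unramified class is a restriction, so its corestriction is a multiple of the degree. Hence the classes in $\mathrm{cor}_{E_2/E_1}H^1(G_{E_2,S},W')$ are trivial at every $w$, and $\mathrm{cor}_{E_2/E}=0$.
\end{proof}

\subsection{A lemma on cocycles}

\begin{lemm}\label{cocycle}
Let $E$ be a field of characteristic prime to $2n$. Let $\rho:\Delta\to\GL_n(E)$ be a representation of a group with Zariski dense image, and let $\xi:\Delta\to\mathfrak{sl}_n(E)$ be a cocycle for the adjoint action. Fix $0<a<n$. Suppose that for every $\gamma$ in some coset of a subgroup of finite index there is an idempotent $e(\gamma)$ of rank $a$, commuting with $\rho(\gamma)$, such that $\tr(e(\gamma)\xi(\gamma))=0$. Then $\xi$ is a coboundary in $M_n(E)$.
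\end{lemm}

\begin{proof}
We may assume $E$ algebraically closed. Let $\widetilde H$ be the Zariski closure of the image of $(\xi,\rho)$ in $\mathfrak{sl}_n\rtimes\GL_n$. It surjects onto $\GL_n$, and the reduced kernel is a $\GL_n$-stable closed subgroup of $\mathfrak{sl}_n$. If this kernel is finite, it is fixed by $\GL_n$ and so is zero. Otherwise its Lie algebra is a non-zero submodule of the simple module $\mathfrak{sl}_n$, and the kernel is all of $\mathfrak{sl}_n$. Thus $\widetilde H\to\GL_n$ is either a universal homeomorphism or a trivial vector bundle.

Let $C$ be the variety of pairs $(h,e)$, with $h\in\GL_n$ regular semisimple and $e$ an idempotent of rank $a$ commuting with $h$. It is irreducible and finite over the regular semisimple locus. So $\widetilde C=\widetilde H\times_{\GL_n}C$ is irreducible, and finite over a dense open subset of $\widetilde H$.

Since $\widetilde H$ is connected, the given coset has dense image in it. The points $(\xi(\gamma),\rho(\gamma),e(\gamma))$ with $\rho(\gamma)$ regular semisimple are therefore dense in $\widetilde C$. Hence $\tr(ex)=0$ for all $(x,h,e)\in\widetilde C$. The idempotents of rank $a$ commuting with $h$, together with $1$, span $E[h]$. So $\tr(hx)=0$ on a dense subset of $\widetilde H$, and hence on $\widetilde H$.

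This says that $(1+\epsilon\xi)\rho$ and $\rho$ have the same trace over $E[\epsilon]/(\epsilon^2)$. By Carayol's lemma \cite[Thm.~1]{Ca} they are conjugate, so $\xi$ is a coboundary.
\end{proof}

\end{document}
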